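\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GB}{\mathrm{GB}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}

\title{Weight-six bicycle codes\\beyond square root distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit family of generalized bicycle codes, each defined by two binary trinomials, which encode $\Theta(n^{1/3})$ logical qubits in $n$ physical qubits and have distance $\Theta(n^{\log_8 3})$, where $\log_8 3 = 0.528\ldots$ All checks have weight six, and the codes may also be presented as bivariate bicycle codes. Previously the best distance known to be attainable in these classes was of order $n^{1/2}$, and it was open whether a larger exponent is possible. The proof lifts a logical operator to a three-dimensional lattice and coarse-grains it along the Frobenius map. The length of the code is chosen so that this procedure ends in a nonzero relation between stabilizer generators, and the distance is obtained by comparing how the operator and the relation grow from one scale to the next. We also compute the number of logical qubits exactly.
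\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Generalized bicycle (GB) codes are CSS codes whose check matrices consist of two circulant blocks, so that a code is specified by a pair of binary polynomials \cite{MMM,KP13,PK21}. Replacing the cyclic group by another finite abelian group gives abelian two-block codes \cite{LP}, and for a product of two cyclic groups one speaks of bivariate bicycle codes. The case of two trinomials has attracted most attention. Its checks have weight six, only two more than in the toric code, and yet it contains some of the most efficient known quantum memories of moderate size, such as the $[[144,12,12]]$ code of \cite{BB}.

Much less is known about the distance $d$ of these codes when the length $n$ grows and the check weight $w$ is fixed. Wang and Pryadko \cite{WP} showed that GB codes attain $d = \Omega(n^{1/2})$ for every $w \geq 4$, and that this is optimal for $w=4$. They also derived upper bounds from the theorem of Bravyi and Terhal \cite{BT}. These were extended in \cite{AGRSZ} to all abelian two-block codes, with the result $d = O(n^{(w-3)/(w-2)})$. For weight six this leaves the best exponent anywhere between $\frac12$ and $\frac34$. The exhaustive computations in \cite{WP} were consistent with square root scaling, but could not decide whether the exponent exceeds $\frac12$. Recently, explicit GB codes of weight six with dimension and distance both of order $n^{1/3}$ were given in \cite{ADVK}. General quantum LDPC codes are known to surpass $n^{1/2}$ \cite{HHO,PK22}, but those constructions use large matrices over a group ring and do not produce bicycle codes.

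A second line of work concerns fracton models on three-dimensional tori, which include Haah's cubic code \cite{Haah11} and Yoshida's fractal codes \cite{Yoshida}. Many of them are abelian two-block codes, see \cite{HAW}. For a torus of linear size $L$, square root distance means $L^{3/2}$. Haah obtained superlinear lower bounds from the absence of string operators \cite[Section 6.2]{HaahThesis}. Kalachev and Panteleev \cite{KalPan} proved a bound $\Omega(L^{\alpha})$ with $\alpha \approx 1.306$ for a fractal family with checks of weight six. Neither result reaches $L^{3/2}$.

In this article we show that weight six suffices to pass the square root. Let $m \geq 1$, $q = 4^m$ and $N = q^3-1$. We consider the GB code of length $n = 2N$ defined, modulo $t^N-1$, by
\begin{equation} \label{eq:intro_pols}
a = 1 + t^{\,q+N/3} + t^{\,q^2+2N/3}, \qquad b = t + t^{\,q+2N/3} + t^{\,q^2+N/3}.
\end{equation}
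We prove that its dimension and distance satisfy
\begin{equation}
k = \frac43 \left( 2^m - (-1)^m \right)^2, \qquad \frac{9^m}{480} \leq d \leq 9^m+1 .
\end{equation}
Thus $k = \Theta(n^{1/3})$ and $d = \Theta(n^{\log_8 3})$. We know of no earlier published family of abelian two-block codes, of any bounded weight, whose distance was shown to grow faster than $n^{1/2}$.

The argument has three ingredients. Firstly, the element $t^{N/3}$ plays the role of a cube root of unity. It lets a pair of binary trinomials imitate a translationally invariant code over $\FF_4$ on $\ZZ^3$ whose checks are supported on tetrahedra. Secondly, for such a code we compare two kinds of objects under coarse-graining. A nonzero relation between checks occupies at least six of the eight parity classes at every scale, while the coarse-grained version of an undetectable error has, on these six classes together, at most twice the original weight. The ratio $6/2$ is the source of the exponent. Thirdly, for $N = q^3-1$ the $q$-th power map sends the checks to linear combinations of themselves. As a consequence, coarse-graining a logical operator by the factor $q$ turns it into a nonzero relation, up to a small correction.

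Several of our tools are taken from earlier work. The description of lattice codes by Laurent polynomials, and the use of the Frobenius map for coarse-graining, follow Haah \cite{Haah13,Haah14}. The pair of polynomials over $\FF_4$ which we use defines one of the two conjugate lines into which the curve of the cubic code splits, a splitting exploited in \cite{Haah13} to count ground states. Bounding weights by separating a polynomial into parity classes goes back at least to Massey, Costello and Justesen \cite{MCJ}. Logical operators in the shape of a Sierpi\'nski triangle, which give our upper bound, are familiar from \cite{Yoshida}.

Section 2 introduces the codes and computes their dimension. Section 3 contains the comparison between errors and relations. It takes place on the infinite lattice and does not involve boundary conditions. In Section 4 we prove the distance bounds and record some consequences. Examples are given in Section 5, and a standard character sum is evaluated in Appendix A.

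We list some questions which remain open. The best exponent for weight six now lies between $\log_8 3$ and $\frac34$, and we do not know its value. Square root distance is optimal for weight four and not for weight six, so the only undecided weight is five. Our circulant sizes are composite and our trinomials mix the two variables of the bivariate presentation, so the result does not cover the prime sizes enumerated in \cite{WP} or the special ansatz with pure powers used in \cite{BB}. Finally, the result is asymptotic. We made no attempt to optimize the constant $480$, and our lower bound exceeds $\sqrt n$ only for lengths far outside the practical range.

\section{Bicycle codes and group rings}

In this section we recall the algebraic description of GB codes and introduce the family studied in the paper. Throughout, $N$ is an odd positive integer and
\begin{equation}
R = \FF_2[t]/(t^N-1).
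\end{equation}
For $u \in R$ we write $|u|$ for the number of nonzero coefficients and put $\overline u(t) = u(t^{-1})$. Elements of $R$ may be evaluated at $N$-th roots of unity in an algebraic closure of $\FF_2$. We fix a primitive cube root of unity $\omega$ in this closure, so that $\FF_4 = \{0,1,\omega,\omega^2\}$ and $1+\omega+\omega^2=0$.

\begin{defn}
Let $a,b \in R$, and identify them with the circulant matrices by which they act on $R$. The code $\GB(a,b)$ is the CSS code on $n=2N$ qubits with check matrices
\begin{equation}
H_X = \begin{pmatrix} a & b \end{pmatrix}, \qquad H_Z = \begin{pmatrix} \overline b & \overline a \end{pmatrix}.
\end{equation}
Its checks have weight $|a|+|b|$. A pair $(u,v) \in R^2$ is called a cycle if $au+bv=0$, and a boundary if $(u,v) = (bh,ah)$ for some $h \in R$. The weight of $(u,v)$ is $|u|+|v|$.
\end{defn}

Cycles are the $Z$ type Pauli operators which commute with all checks, and boundaries are the $Z$ type stabilizers. The number $k$ of logical qubits is the dimension of the space of cycles modulo boundaries. The weight preserving map $(u,v) \mapsto (\overline v, \overline u)$ takes $\ker (H_Z)$ onto the cycles and the row space of $H_X$ onto the boundaries. Hence the $X$ and $Z$ distances agree, and $d$ is the least weight of a cycle which is not a boundary.

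The following criterion is well known, see e.g.\ \cite{PK21} for the formula for $k$.

\begin{lem} \label{lem:logical}
Let $\mathcal Z$ be the set of $N$-th roots of unity $\beta$ with $a(\beta) = b(\beta)=0$. A cycle $(u,v)$ is a boundary if and only if $u(\beta)=v(\beta)=0$ for every $\beta \in \mathcal Z$. Moreover, $k = 2 |\mathcal Z|$.
\end{lem}
\begin{proof}
As $N$ is odd, $R$ is the product of the fields $\FF_2(\beta)$, with one factor for each conjugacy class of $N$-th roots of unity. In a factor where $(a,b)$ is nonzero, the solutions of $au+bv=0$ are the multiples of $(b,a)$, so every cycle is a boundary. In a factor where $a=b=0$, every pair is a cycle and only zero is a boundary. Factors of the second kind have total dimension $|\mathcal Z|$ over $\FF_2$.
\end{proof}

\begin{defn} \label{def:family}
Let $m \geq 1$, $q = 4^m$ and $N = q^3-1$. Define elements of $R$ by
\begin{equation}
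x = t, \qquad y = t^q, \qquad z = t^{q^2}, \qquad s = t^{2N/3}.
\end{equation}
We let $\mathfrak C_m = \GB(a,b)$, where
\begin{equation} \label{eq:ab}
a = 1 + s^2 y + s z, \qquad b = x + s y + s^2 z.
\end{equation}
\end{defn}

These are the polynomials \eqref{eq:intro_pols}. Since $q^2 < N/3$, the three exponents of $a$ lie in different thirds of the interval $[0,N)$, and the same holds for $b$. So $|a|=|b|=3$. The element $s$ has order three. Using $q \equiv 1 \pmod 3$ and $q^3 \equiv 1 \pmod N$ we find
\begin{equation} \label{eq:Frob_monomials}
x^q = y, \qquad y^q = z, \qquad z^q = x, \qquad s^q = s.
\end{equation}

\begin{rmk}
The code $\mathfrak C_m$ is not a union of disconnected smaller codes. Indeed, the group generated by the monomials of $a$ contains $sz$ and $(s^2y)^q = s^2 z$. Therefore it contains $s$ and $z$, and $z$ generates the group of all monomials.
\end{rmk}

\begin{prop} \label{prop:dimension}
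For the code $\mathfrak C_m$, every $\beta \in \mathcal Z$ satisfies $s(\beta) \in \{\omega,\omega^2\}$, and
\begin{equation}
k = \frac43 \left( 2^m - (-1)^m \right)^2.
\end{equation}
In particular $\mathcal Z$ is not empty.
\end{prop}
\begin{proof}
The $N$-th roots of unity are the nonzero elements of $\FF_{q^3}$. If $s(\beta)=1$, then $a(\beta)+b(\beta) = 1+\beta$, while $a(1)=1$. Hence no such $\beta$ is in $\mathcal Z$. Squaring permutes $\mathcal Z$ and exchanges the values $\omega,\omega^2$ of $s$. It follows that $|\mathcal Z| = 2|\mathcal Z'|$, where $\mathcal Z' = \{\beta \in \mathcal Z \, | \, s(\beta)=\omega\}$.

The solutions of the two independent linear equations
\begin{equation}
1 + \omega^2 Y + \omega Z = 0, \qquad X + \omega Y + \omega^2 Z = 0
\end{equation}
form the line $(X,Y,Z) = (1+\tau, 1+\omega \tau, 1+\omega^2 \tau)$. Thus $(\beta,\beta^q,\beta^{q^2})$ is a solution if and only if $\beta = 1+\tau$ with $\tau^q = \omega \tau$. Every such $\beta$ is a nonzero element of $\FF_{q^3}$. The value $\tau=0$ gives $s(\beta)=1$ and may be discarded.

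For $c \in \FF_q$ put $\chi(c) = c^{(q-1)/3}$. A nonzero $\tau$ satisfies $\tau^q = \omega\tau$ if and only if $c = \tau^3$ belongs to $\FF_q$ and $\chi(c) = \omega$. In this case
\begin{equation}
\beta^{1+q+q^2} = (1+\tau)(1+\omega\tau)(1+\omega^2\tau) = 1+c,
\end{equation}
so $s(\beta) = \chi(1+c)^2$. This equals $\omega$ exactly when $\chi(1+c) = \omega^2$. Every nonzero $c$ has three cube roots, so $|\mathcal Z'| = 3M$, where
\begin{equation} \label{eq:M}
M = \left| \{ c \in \FF_q \, | \, \chi(c) = \omega, \ \chi(1+c) = \omega^2 \} \right|.
\end{equation}
Lemma \ref{lem:logical} gives $k = 12M$, and $M$ is evaluated in Lemma \ref{lem:cyclotomic}.
\end{proof}

\section{Tetrahedral codes and coarse-graining}

We now leave the cyclic group and work with arbitrary functions $\ZZ^3 \to \FF_4$. The aim of this section is Proposition \ref{prop:local}, which says that a cycle must be heavy if its coarse-grained version covers a nonzero relation.

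Let $e_1,e_2,e_3$ be the standard basis of $\ZZ^3$. We put $e_0=0$ and
\begin{equation}
E = \{e_0,e_1,e_2,e_3\}.
\end{equation}
Here $x,y,z$ denote the translations by $e_1,e_2,e_3$. For example, $(xu)(\lambda) = u(\lambda-e_1)$. The support of a pair of functions is the set of points at which at least one of them is nonzero.

\subsection{Cycles and relations}

\begin{defn} \label{def:tetra}
A tetrahedral pair consists of two polynomials
\begin{equation}
f = f_0 + f_1 x + f_2 y + f_3 z, \qquad g = g_0 + g_1 x + g_2 y + g_3 z
\end{equation}
over $\FF_4$ such that any two of the four vectors $(f_i,g_i) \in \FF_4^2$ are linearly independent. A cycle for $(f,g)$ is a pair of functions $(u,v)$ with $fu+gv=0$. A relation for $(f,g)$ is a function $w$ with $fw=gw=0$.
\end{defn}

A relation describes a product of stabilizer generators, possibly infinite, which equals the identity.

\begin{exmp} \label{ex:pair}
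The polynomials
\begin{equation} \label{eq:fg}
f = 1 + \omega^2 y + \omega z, \qquad g = x + \omega y + \omega^2 z
\end{equation}
form a tetrahedral pair. The four vectors are $(1,0)$, $(0,1)$, $(\omega^2,\omega)$, $(\omega,\omega^2)$, and the last two have determinant $\omega+\omega^2=1$.
\end{exmp}

The eight cosets of $2\ZZ^3$ in $\ZZ^3$ may be pictured as the vertices of a cube.

\begin{defn}
A diagonal is a pair of cosets of $2\ZZ^3$ which differ by $(1,1,1)$. A hexagon is the union of the six cosets which remain when one of the four diagonals is removed.
\end{defn}

For $i \neq j$ the vector $e_i-e_j$ has one or two odd coordinates. Hence for every $\lambda$ the four points $\lambda+e_i$ lie on four different diagonals, and exactly three of them belong to any given hexagon.

\begin{lem} \label{lem:cycle}
Let $(u,v)$ be a cycle for a tetrahedral pair and let $S$ be its support. For every hexagon $H$ and every finite set $B \subset \ZZ^3$ we have
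\begin{equation}
|(S+E) \cap H \cap B| \leq 2 \, |S \cap (B-E)|.
\end{equation}
\end{lem}
\begin{proof}
Put $c_i(\lambda) = f_i u(\lambda) + g_i v(\lambda)$. If $\lambda \notin S$, all four numbers $c_i(\lambda)$ vanish. If $\lambda \in S$, at most one of them vanishes, by Definition \ref{def:tetra}. The cycle condition reads
\begin{equation} \label{eq:cycle_cond}
\sum_{i=0}^3 c_i(\mu-e_i) = 0 \qquad \text{for every } \mu \in \ZZ^3.
\end{equation}
Let every $\lambda \in S$ send to $\lambda+e_i$ the mass $1$ if $c_i(\lambda)=0$, and the mass $\frac12$ otherwise.

Every point $\mu \in S+E$ receives mass at least $1$. Indeed, write $\mu = \lambda+e_i$ with $\lambda \in S$. If $c_i(\lambda)=0$, there is nothing to check. Otherwise \eqref{eq:cycle_cond} provides $j \neq i$ with $c_j(\mu-e_j) \neq 0$, and $\mu$ receives $\frac12$ from both $\lambda$ and $\mu-e_j$.

On the other hand, only three of the points $\lambda+e_i$ are in $H$. So the total mass sent from $\lambda$ into $H$ is at most $1+\frac12+\frac12=2$. It remains to note that points of $B$ receive mass only from $S \cap (B-E)$.
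\end{proof}

\begin{lem} \label{lem:relation}
Let $w$ be a relation for a tetrahedral pair, with $w(0) \neq 0$. Then there exists a hexagon each of whose six cosets contains a point $\delta \in [-2,1]^3$ with $w(\delta) \neq 0$.
\end{lem}
\begin{proof}
For every $\mu \in \ZZ^3$ we have
\begin{equation}
\sum_{i=0}^3 w(\mu-e_i) \, (f_i,g_i) = 0 \qquad \text{in } \FF_4^2.
\end{equation}
By Definition \ref{def:tetra}, this gives the following rule:
\begin{equation} \label{eq:rule}
\text{if one of the values } w(\mu-e_i) \text{ is nonzero, at most one of them is zero.}
\end{equation}

Call a coset of $2\ZZ^3$ empty if $w$ vanishes at all of its points in $[-2,1]^3$. We have to show that all empty cosets belong to one diagonal. Denote the coset of $0$ by $[0]$, the coset of $(1,1,1)$ by $[*]$, and the coset of $e_i-e_j$ by $[ij]=[ji]$. These are all eight cosets. The diagonals are $\{[0],[*]\}$ and the three pairs $\{[ij],[kl]\}$ with $\{i,j,k,l\}=\{0,1,2,3\}$. If no $[ij]$ is empty, we are done.

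Suppose that $[ij]$ is empty and let $k,l$ be the remaining indices. Apply \eqref{eq:rule} to $\mu=e_i$. Since $w(0) \neq 0$ and $w(e_i-e_j)=0$, we get
\begin{equation}
w(e_i-e_k) \neq 0, \qquad w(e_i-e_l) \neq 0.
\end{equation}
So $[ik]$ and $[il]$ are not empty. By symmetry, neither are $[jk]$ and $[jl]$. Next take $\mu = e_i+e_j-e_k$. Then
\begin{equation}
\mu - e_j = e_i-e_k, \qquad \mu-e_k \in [ij], \qquad \mu-e_l \in [*],
\end{equation}
and these three points lie in $[-2,1]^3$. The function $w$ is nonzero at the first point and zero at the second, so by \eqref{eq:rule} it is nonzero at the third. Thus $[*]$ is not empty. As $[0]$ is not empty either, the only cosets which may be empty are $[ij]$ and $[kl]$.
\end{proof}

\subsection{Iteration over scales}

Let $(f,g)$ be a tetrahedral pair and let $r \geq 0$. Because the characteristic is two,
\begin{equation} \label{eq:Frob_f}
f^{2^r} = f_0^{2^r} + f_1^{2^r} x^{2^r} + f_2^{2^r} y^{2^r} + f_3^{2^r} z^{2^r},
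\end{equation}
and similarly for $g$. The operators $f^{2^r}$ and $g^{2^r}$ therefore act separately on each coset $\lambda+2^r\ZZ^3$. If we identify this coset with $\ZZ^3$ by $\mu \mapsto \lambda+2^r\mu$, they act as the pair with coefficients $f_i^{2^r}, g_i^{2^r}$. This pair is again tetrahedral, since squaring is an automorphism of $\FF_4$. Hence Lemmas \ref{lem:cycle} and \ref{lem:relation} are available at every scale.

\begin{defn}
Let $(u,v)$ be a cycle for $(f,g)$. Its $r$-th coarse-graining is
\begin{equation}
(u_r,v_r) = \left( g^{2^r-1} u, \ f^{2^r-1} v \right).
\end{equation}
We denote the support of $(u_r,v_r)$ by $S_r$.
\end{defn}

Note that $S_0$ is the support of $(u,v)$. We have
\begin{equation} \label{eq:coarse_cycle}
f^{2^r} u_r + g^{2^r} v_r = (fg)^{2^r-1} (fu+gv) = 0,
\end{equation}
so $(u_r,v_r)$ restricts to a cycle on each coset of $2^r\ZZ^3$. Moreover, $u_{r+1} = g^{2^r}u_r$ and $v_{r+1} = f^{2^r}v_r$. By \eqref{eq:Frob_f} this implies
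\begin{equation} \label{eq:support_step}
S_{r+1} \subset S_r + 2^r E.
\end{equation}

\begin{prop} \label{prop:local}
Let $(u,v)$ be a cycle and $w$ a nonzero relation for a tetrahedral pair. Let $h \geq 1$ and $q = 2^h$, and suppose that
\begin{equation} \label{eq:cover}
\supp(w) \subset S_0 \cup S_h.
\end{equation}
Then some translate of the cube $[0,4q-4]^3$ by a vector of $\ZZ^3$ contains at least $6^h/(2^h+1)$ points of $S_0$.
\end{prop}
\begin{proof}
Translating all three functions, we may assume that $w(0) \neq 0$.

First we construct sets $X_0,\dots,X_h$ with the following properties:
\begin{itemize}
\item $X_r$ consists of $6^r$ points, pairwise incongruent modulo $2^r\ZZ^3$,
\item $X_r \subset \supp(w)$,
\item $X_r \subset [-2(2^r-1), \, 2^r-1]^3$.
\end{itemize}
Put $X_0=\{0\}$ and suppose that $X_r$ has been constructed. We have $f^{2^r}w=g^{2^r}w=0$, so for each $\lambda \in X_r$ Lemma \ref{lem:relation} applies to the function $\mu \mapsto w(\lambda+2^r\mu)$. It yields a hexagon $H_\lambda$ and six vectors $\delta \in [-2,1]^3$, one in each coset of $H_\lambda$, with $w(\lambda+2^r\delta) \neq 0$. Let $X_{r+1}$ consist of all the points $\lambda+2^r\delta$ obtained in this way. The three properties are inherited. If we put $T_r = X_r + 2^r\ZZ^3$, then
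\begin{equation} \label{eq:T}
T_r = \bigsqcup_{\lambda \in X_r} (\lambda+2^r\ZZ^3), \qquad T_{r+1} = \bigsqcup_{\lambda \in X_r} (\lambda+2^r H_\lambda).
\end{equation}

Next we estimate the size of $S_r$ inside $T_r$. For $0 \leq r \leq h$ let
\begin{equation}
B_r = \ZZ^3 \cap [-3q+2+2^r, \, q-1]^3.
\end{equation}
Then $X_h \subset B_h \subset B_0$, and $B_{r+1}-2^rE \subset B_r$ for $r<h$. Fix $r<h$ and $\lambda \in X_r$. By \eqref{eq:coarse_cycle}, we may apply Lemma \ref{lem:cycle} to the cycle $\mu \mapsto (u_r,v_r)(\lambda+2^r\mu)$, the hexagon $H_\lambda$ and the set $\{\mu \, | \, \lambda+2^r\mu \in B_{r+1}\}$. Together with \eqref{eq:support_step} this gives
\begin{equation}
|S_{r+1} \cap (\lambda+2^rH_\lambda) \cap B_{r+1}| \leq 2 \, |S_r \cap (\lambda+2^r\ZZ^3) \cap B_r|.
\end{equation}
Summing over $\lambda \in X_r$ and using \eqref{eq:T}, we obtain
\begin{equation}
|S_{r+1} \cap T_{r+1} \cap B_{r+1}| \leq 2 \, |S_r \cap T_r \cap B_r|.
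\end{equation}
Since $T_0 = \ZZ^3$, it follows that $|S_h \cap T_h \cap B_h| \leq 2^h |S_0 \cap B_0|$.

By \eqref{eq:cover}, each point of $X_h$ belongs to $S_h \cap T_h \cap B_h$ or to $S_0 \cap B_0$. Therefore
\begin{equation}
6^h = |X_h| \leq (2^h+1) \, |S_0 \cap B_0|.
\end{equation}
The cube $B_0$ is a translate of $[0,4q-4]^3$.
\end{proof}

It is essential that Lemma \ref{lem:cycle} holds for every hexagon, because the hexagons in this proof are dictated by $w$. If we kept all eight cosets, the factor $2$ would become $\frac52$. The ratio $6 / \frac52$ is smaller than $2^{3/2}$, so it would not suffice to pass the square root.

\section{Distance theorem}

We return to the code $\mathfrak C_m$ and the notation of Definition \ref{def:family}. Let
\begin{equation}
R' = \FF_4[t]/(t^N-1),
\end{equation}
and regard the polynomials $f,g$ of \eqref{eq:fg} as elements of $R'$ through $x=t$, $y=t^q$, $z=t^{q^2}$. They are obtained from $a,b$ by replacing $s$ with $\omega$. To use Proposition \ref{prop:local} we have to produce a relation from a logical operator. This is the step which depends on the choice $N=q^3-1$.

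\begin{lem} \label{lem:conversion}
Suppose that $U,V \in R'$ satisfy $fU+gV=0$. Then the elements
\begin{equation} \label{eq:w12}
w_1 = g^{q-1}U + \omega^2 U, \qquad w_2 = f^{q-1}V + V + \omega U
\end{equation}
are annihilated by both $f$ and $g$. If $\beta$ is an $N$-th root of unity with $f(\beta)=g(\beta)=0$ and $(U(\beta),V(\beta)) \neq (0,0)$, then $w_1 \neq 0$ or $w_2 \neq 0$.
\end{lem}
\begin{proof}
The $q$-th power map is a ring endomorphism of $R'$. It fixes $\FF_4$ because $q$ is a power of $4$. Hence \eqref{eq:Frob_monomials} gives
\begin{equation} \label{eq:Frob_fg}
g^q = y + \omega z + \omega^2 x = \omega^2 g, \qquad f^q = 1 + \omega^2 z + \omega x = f + \omega g.
\end{equation}
Using these identities and $fU=gV$, we compute
\begin{align}
g w_1 &= (g^q+\omega^2 g) U = 0, & f w_1 &= (g^q+\omega^2 g) V = 0, \\
g w_2 &= (f^q+f+\omega g) U = 0, & f w_2 &= (f^q+f+\omega g) V = 0. \nonumber
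\end{align}
Finally, $w_1(\beta) = \omega^2 U(\beta)$ and $w_2(\beta) = V(\beta)+\omega U(\beta)$. These cannot both vanish.
\end{proof}

\begin{theorem} \label{thm:main}
For every $m \geq 1$, the code $\mathfrak C_m$ has checks of weight six and parameters
\begin{equation}
n = 2(64^m-1), \qquad k = \frac43 \left( 2^m-(-1)^m \right)^2, \qquad \frac{9^m}{480} \leq d \leq 9^m+1.
\end{equation}
\end{theorem}
\begin{proof}
In view of Proposition \ref{prop:dimension}, only the bounds on $d$ remain to be shown. Put $h=2m$, so that $q=2^h$ and $3^h=9^m$.

\emph{Lower bound.} Let $(u,v) \in R^2$ be a cycle which is not a boundary. By Lemma \ref{lem:logical}, there exists $\beta \in \mathcal Z$ with $(u(\beta),v(\beta)) \neq (0,0)$. As $u$ and $v$ have binary coefficients, $\beta^2$ has the same property. By Proposition \ref{prop:dimension} we may thus assume that $s(\beta)=\omega$. Then $f(\beta)=a(\beta)=0$ and $g(\beta)=b(\beta)=0$.

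Consider the element $\pi = 1+\omega^2 s+\omega s^2$ of $R'$. It satisfies $s\pi=\omega\pi$ and $\pi(\beta)=1$. In particular $a\pi=f\pi$ and $b\pi=g\pi$. Put $U=\pi u$ and $V=\pi v$. Then
\begin{equation}
fU+gV = \pi (au+bv) = 0, \qquad (U(\beta),V(\beta)) \neq (0,0).
\end{equation}
Let $\Sigma \subset \ZZ/N\ZZ$ be the set of exponents which occur in $U$ or in $V$. Since $\pi$ has three terms,
\begin{equation} \label{eq:Sigma}
|\Sigma| \leq 3 (|u|+|v|).
\end{equation}
By Lemma \ref{lem:conversion}, one of the two elements \eqref{eq:w12} is nonzero. Call it $w$.

Now we lift to the lattice along the surjective homomorphism
\begin{equation} \label{eq:rho}
\rho : \ZZ^3 \to \ZZ/N\ZZ, \qquad \rho(\lambda) = \lambda_1 + q\lambda_2 + q^2\lambda_3.
\end{equation}
An element $\sum_i c_i t^i$ of $R'$ is lifted to the function $\lambda \mapsto c_{\rho(\lambda)}$. Multiplication by $x,y,z$ in $R'$ then becomes translation by $e_1,e_2,e_3$. Hence the lift of $(U,V)$ is a cycle for the tetrahedral pair of Example \ref{ex:pair}, with support $S_0=\rho^{-1}(\Sigma)$, and the lift of $w$ is a nonzero relation. By \eqref{eq:w12}, this relation is a linear combination of $U$, $V$ and the two components $g^{q-1}U$, $f^{q-1}V$ of the $h$-th coarse-graining. So condition \eqref{eq:cover} holds. Proposition \ref{prop:local} provides a translate $B$ of $[0,4q-4]^3$ with
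\begin{equation} \label{eq:lower_window}
|S_0 \cap B| \geq \frac{6^h}{2^h+1} \geq \frac45 \cdot 3^h,
\end{equation}
where we used $h \geq 2$.

On the lattice points of $[0,q-1]^3$ the integer $\lambda_1+q\lambda_2+q^2\lambda_3$ takes each of the values $0,1,\dots,N$ once. Thus $\rho$ is at most two-to-one on every translate of this cube. The lattice points of $B$ are covered by $64$ such translates, so $|S_0 \cap B| \leq 128 |\Sigma|$. Combining this with \eqref{eq:Sigma} and \eqref{eq:lower_window}, we find
\begin{equation}
|u|+|v| \geq \frac{1}{3 \cdot 128} \cdot \frac45 \cdot 3^h = \frac{9^m}{480}.
\end{equation}

\emph{Upper bound.} By \eqref{eq:Frob_monomials} we have $b^q = y+sz+s^2x = s^2 b$ in $R$. Therefore
\begin{equation} \label{eq:Sierpinski}
(u,v) = \left( 0, \ b^{q-1}+s^2 \right)
\end{equation}
is a cycle. For $\beta \in \mathcal Z$ we have $v(\beta) = s(\beta)^2 \neq 0$. As $\mathcal Z$ is not empty, Lemma \ref{lem:logical} shows that this cycle is not a boundary. Finally, $b^{q-1} = \prod_{r=0}^{h-1} b^{2^r}$ is a product of $h$ trinomials, so $|v| \leq 3^h+1$.
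\end{proof}

\begin{cor} \label{cor:asymptotic}
There exist GB codes defined by two trinomials with $n \to \infty$ and
\begin{equation}
k = \Theta \left( n^{1/3} \right), \qquad d = \Theta \left( n^{\log_8 3} \right).
\end{equation}
In particular $d/\sqrt n$ grows as a positive power of $n$. The same is true for bivariate bicycle codes defined by two trinomials on $\ZZ/\ell\ZZ \times \ZZ/\ell'\ZZ$, with both $\ell$ and $\ell'$ tending to infinity.
\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{thm:main}, since $\log_{64} 9 = \log_8 3$ and $9>8$. For the second, put $\ell = 3(q-1)$ and $\ell' = (q^2+q+1)/3$, so that $N=\ell\ell'$. Writing $q = 1+3c$ we get $\ell=9c$ and $\ell' = 1+3c(1+c)$. These numbers are coprime, so $\ZZ/N\ZZ \cong \ZZ/\ell\ZZ \times \ZZ/\ell'\ZZ$.
\end{proof}

\section{Examples}

The examples below show what the codes look like for small $m$, explain the role of the element $s$, and describe the codes as lattice models.

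\subsection{The first members of the family}

For $m=1,2,3$, Theorem \ref{thm:main} gives
\begin{equation}
(n,k) = (126,12), \quad (8190,12), \quad (524286,108).
\end{equation}
For $m=1$ we have $N=63$ and
\begin{equation}
a = 1+t^{25}+t^{58}, \qquad b = t+t^{37}+t^{46}.
\end{equation}
Put $\theta=t^9$. Then $\theta^7=1$ and $b = t\theta^4(1+\theta+\theta^3)$. The polynomial $1+\theta+\theta^2+\theta^4$ is the complementary factor of $1+\theta+\theta^3$ in the squarefree polynomial $\theta^7-1$. It is therefore annihilated by $b$, and it does not vanish at any point of $\mathcal Z$. So $\mathfrak C_1$ has $d \leq 4$. We see that the upper bound $9^m+1$ need not be attained, and that the advantage of the family appears only at large lengths.

\subsection{The sector \texorpdfstring{$s=1$}{s=1}}

There is no tetrahedral pair with coefficients in $\FF_2$, because $\FF_2^2$ has only three nonzero vectors. This is the reason for introducing $s$. The price is an additional sector, in which $s$ acts trivially and the checks become
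\begin{equation}
1+y+z, \qquad x+y+z.
\end{equation}
Here the coefficient vectors of $y$ and $z$ coincide, so Section 3 does not apply. Indeed, the sum of the two checks is $1+x$, which means that the corresponding lattice model has string operators along the first axis. They do no harm in $\mathfrak C_m$. By Proposition \ref{prop:dimension}, no common root of $a$ and $b$ has $s=1$, so this sector carries no logical qubits.

\subsection{A local code in three dimensions}

Let $\Lambda \subset \ZZ^3$ be the preimage under \eqref{eq:rho} of the subgroup of order three. Grouping together the qubits whose labels differ by a power of $s$, we obtain a model with six qubits on each site of the twisted torus $\ZZ^3/\Lambda$. By \eqref{eq:ab}, every check is supported on a translate of $E$ or of $-E$. The set of checks is preserved by the action of $\ZZ^3$ through $\rho$.

This torus has volume $N/3$ and no short period. Suppose that all coordinates of $\lambda \in \Lambda$ are smaller than $(q-1)/3$ in absolute value. Then $\mu=3\lambda$ satisfies $\rho(\mu)=0$ and $|\mu_i| \leq q-2$. The integer $\mu_1+q\mu_2+q^2\mu_3$ has absolute value less than $N$, so it is zero. Reducing modulo $q$ repeatedly gives $\mu=0$.

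Thus $\mathfrak C_m$ is a geometrically local code on a three-dimensional torus of linear size $L=\Theta(q)$, with checks of weight six and
\begin{equation}
k = \Theta(L), \qquad d = \Theta \left( L^{\log_2 3} \right), \qquad \log_2 3 = 1.584\ldots
\end{equation}
In this picture the logical operator \eqref{eq:Sierpinski} is, up to one qubit, a Sierpi\'nski triangle lying in a plane $\lambda_1+\lambda_2+\lambda_3=\mathrm{const}$. Theorem \ref{thm:main} says that no logical operator, planar or not, is lighter than $9^m$ by more than a constant factor.

\appendix

\section{Jacobi sums} \label{sec:Jacobi}

Here we evaluate the cyclotomic number \eqref{eq:M}. The computation is classical. We use the following case of the Davenport--Hasse lifting theorem \cite[Section 11.5]{BEW}. For a multiplicative character $\psi$ of order three of a finite field $F$, let
\begin{equation}
J(\psi) = \sum_{c \in F \setminus \{0,1\}} \psi(c)\psi(1-c).
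\end{equation}
If $\psi'$ is the composition of $\psi$ with the norm from an extension of $F$ of degree $m$, then $-J(\psi') = (-J(\psi))^m$.

\begin{lem} \label{lem:cyclotomic}
Let $q=4^m$ and $\chi(c) = c^{(q-1)/3}$. The number $M$ of $c \in \FF_q$ with $\chi(c)=\omega$ and $\chi(1+c)=\omega^2$ is
\begin{equation}
M = \frac19 \left( 2^m-(-1)^m \right)^2.
\end{equation}
\end{lem}
\begin{proof}
Let $\zeta$ be a primitive complex cube root of unity, and let $\psi$ be the character of $\FF_4^\times$ with $\psi(\omega)=\zeta$. The map $\chi$ is the norm from $\FF_q$ to $\FF_4$. Put $\psi'=\psi \circ \chi$. Directly from the definition $J(\psi)=2$, so $J(\psi')=-(-2)^m$.

By orthogonality of characters,
\begin{equation}
9M = \sum_{i,j=0}^2 \zeta^{-i-2j} J_{ij}, \qquad J_{ij} = \sum_{c \neq 0,1} \psi'(c)^i \, \psi'(1+c)^j.
\end{equation}
We have $J_{00}=q-2$ and $J_{11}=J_{22}=J(\psi')$, the latter number being real. These three terms have coefficient $1$. The remaining six sums equal $-1$. This is immediate if $i=0$ or $j=0$, and for $\{i,j\}=\{1,2\}$ it follows because $c \mapsto c/(1+c)$ permutes $\FF_q \setminus \{0,1\}$. The coefficients of these six terms add up to $3(\zeta+\zeta^2)=-3$. Hence
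\begin{equation}
9M = q+1-2(-2)^m = \left( 2^m-(-1)^m \right)^2.
\end{equation}
\end{proof}

\end{document}
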